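# The Adams spectral sequence is asymptotically algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barthel, Schlank and Stapleton proved that, at a finite height $n$, $K(n)$-local homotopy theory becomes algebraic as the prime grows. We treat the sphere at height $\infty$, where $K(\infty)=H\mathbb F_p$. We write down one commutative differential graded algebra, independent of $p$, that computes the Adams spectral sequence at every odd prime in filtration less than $p$, in all stems and with all differentials. At $p=2$ we let a power of Frobenius grow in place of the prime, and prove that Adams differentials are eventually invariant under $Sq^0$. This gives the conclusion of Minami's new doomsday conjecture for every $Sq^0$-family that supports a nonzero Steenrod operation.

## 1. Introduction

The $K(n)$-local categories are the building blocks of stable homotopy theory, and at fixed finite height they simplify as $p$ grows. Barthel, Schlank and Stapleton made this precise by showing that their ultraproduct over the primes is algebraic [BSS1, BSS2]. Versions at a single large prime are now known [PP, Bar, Aam]. All of these results use the finite cohomological dimension available at finite height.

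At height $\infty$ lie the stable homotopy groups of spheres themselves, and the role of the descent spectral sequence is played by the classical Adams spectral sequence. As [BSS1] recalls, no algebraic model is expected there. To our knowledge, even the $E_2$-term at odd primes has been described in all stems only through filtration $3$ [Liu, Aik]. We show that a model exists in a band of filtrations that grows with $p$, and that it is the same for all primes.

**Theorem 1.1.** *Let $p$ be odd. In filtration less than $p$, the Adams spectral sequence of the sphere is the $(p,v_1,v_2,\dots)$-adic spectral sequence of the free graded commutative algebra on two row vectors $v,z$ and two strictly upper triangular matrices $h,b$, with*
$$dv=pz+vh,\qquad dh=pb-hh,\qquad dz=-vb-zh,\qquad db=bh-hb.$$

Two consequences follow. Each group on each page of the Adams spectral sequence, indexed by the base $p$ digits of its degree, has dimension independent of $p$ for large $p$. Also, $p$ times any element of a positive stable stem has Adams filtration at least $p$.

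The generators are those of May's $E_1$-term [May1], and the individual terms of these equations are familiar from May differentials and cobar formulas [Rav, §§3.2, 4.3]. The content of the theorem is that nothing else occurs, in any stem. The equations are also those of the Weil, or BRST, model of equivariant de Rham theory [Kal], for upper triangular matrices acting on $\mathbb A^\infty$, with the de Rham differential multiplied by $p$.

At $p=2$ there is another asymptotic parameter. The Frobenius operation $Sq^0\colon \mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s,2t}$ organizes the $E_2$-term into families $x_j=(Sq^0)^jx$, about which there are three conjectures:

- Hưng conjectured that $Sq^0$ is eventually an isomorphism on each line [Hu].
- Minami's new doomsday conjecture predicts that only finitely many members of a family survive [Min].
- The uniform doomsday conjecture of [BX] predicts that they die by a formula independent of $j$.

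Results on survival have treated particular families, such as $h_j^2$ [HHR] and $h_j^3$ [BX].

**Theorem 1.2.** *Let $p=2$. Hưng's conjecture holds, and Adams differentials of any fixed length are eventually invariant under $Sq^0$. If, for some $i>0$, we have $Sq^ix_j\neq0$ for all $j$, then there is an $r\le i+1$ such that $d_r(x_j)\neq0$ for all large $j$.*

This does not settle the doomsday conjectures in full, since its hypothesis fails for $h_j^2$. Likewise, Theorem 1.1 says nothing about differentials that leave the band, such as Toda's.

Both proofs replace a cobar construction by a universal cosimplicial ring. At odd primes we also use the comparison with the algebraic Novikov spectral sequence, an idea due to Novikov and Miller [Mil] and developed in [GWX]. At $p=2$ we adapt the ultraproducts of [BSS1], taking them over degrees. An ultraproduct of unlocalized spectra graded by spheres of varying dimension appears, over the primes, in [OAI]. The cohomology obtained by inverting $Sq^0$ was studied in [Pal], and the relation between spherical Witt vectors and Frobenius in [Yu].

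## 2. Main theorems and outline of the proof

### 2.1. The main theorems

Let $W$ be the free graded commutative $\mathbb Z[v_0]$-algebra on the following generators, where odd generators are exterior. Each has a cohomological degree and a weight in $\mathbb N[x]$.

| generator | range | degree | weight | May's name |
|---|---|---|---|---|
| $v_l$ | $l\ge1$ | 0 | $1+x+\dots+x^{l-1}$ | $a_l$ |
| $z_l$ | $l\ge1$ | 1 | $1+x+\dots+x^{l-1}$ | $h_{l,0}$ |
| $h_{il}$ | $1\le i<l$ | 1 | $x^i+\dots+x^{l-1}$ | $h_{l-i,i}$ |
| $b_{il}$ | $1\le i<l$ | 2 | $x^i+\dots+x^{l-1}$ | $b_{l-i,i-1}$ |

Using matrix multiplication, define a $\mathbb Z[v_0]$-linear derivation by
$$dv=v_0z+vh,\qquad dh=v_0b-hh,\qquad dz=-vb-zh,\qquad db=bh-hb. \tag{2.1}$$
Applying $d$ to the first two equations gives $v_0$ times the last two; this calculation does not use commutativity. So $d^2$ vanishes on $v$ and $h$. Since $v,h,dv,dh$ generate $W[1/v_0]$, we have $d^2=0$.

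The part $W(\lambda)$ of weight $\lambda$ is a finite complex of finite free $\mathbb Z[v_0]$-modules. Let $W_p$ be the base change of $W$ to $\mathbb Z_{(p)}$ along $v_0\mapsto p$. The powers of $\mathfrak m=(v_0,v_1,\dots)$ give a spectral sequence with
$$E_1^{a,c}=H^c(\mathfrak m^a/\mathfrak m^{a+1}),\qquad d_r\colon E_r^{a,c}\to E_r^{a+r,c+1}.$$

**Theorem 2.1.** *Let $p$ be odd and $q=2p-2$. Write $N\geq 0$ as $\lambda(p)$, where $\lambda\in\mathbb N[x]$ has coefficients less than $p$. For $s<p$ and $0\le a<q$ there are isomorphisms*
$$\mathrm{Ext}^{s,\,qN+a}\cong E_1^{a,\,s-a}(W_p(\lambda)).$$
*They are compatible with products in this range. They identify every Adams differential $d_{r+1}$ whose target has filtration less than $p$ with the differential $d_r$.*

For example, the equations $dh_{j,j+1}=pb_{j,j+1}$ and $d(z_1z_2)=v_1z_1b_{12}$ give the classical differentials on $h_j$ and $g_0$. The cycle $z_2h_{12}+v_2b_{12}$ is $\beta_2$. The range is nearly sharp: $a_0^ph_1$, of filtration $p+1$, is zero in $\mathrm{Ext}$ but not in the model.

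**Corollary 2.2.** *Fix $\lambda\in\mathbb N[x]$ and $a,s\ge0$, $r\geq 1$. For all large $p$, the group $E_{r+1}^{s,\,q\lambda(p)+a}$ of the Adams spectral sequence has the same dimension as $E_r^{a,s-a}(W(\lambda)\otimes\mathbb Q)$.*

**Corollary 2.3.** *For $p$ odd and $k>0$, every element of $p\cdot\pi_kS$ has Adams filtration at least $p$.*

The bound is attained by $\alpha_p=p\,\alpha_{p/2}$.

Here are the precise statements at the prime $2$.

**Theorem 2.4.** *Let $p=2$ and fix $s_0,m_0\ge0$. There is a $j$ such that the following hold for all $N$ divisible by $2^j$, all $s\le s_0$ and all $|m|\le m_0$.*

1. *The map $Sq^0\colon\mathrm{Ext}^{s,N}\to\mathrm{Ext}^{s,2N}$ and the product map*
$$\bigoplus_b\mathrm{Ext}^{b,m}\otimes\mathrm{Ext}^{s-b,N}\to\mathrm{Ext}^{s,N+m}$$
*are isomorphisms. In particular, $\mathrm{Ext}^{s,N+m}=0$ for $m<0$.*

2. *The resulting isomorphisms*
$$\Phi\colon\mathrm{Ext}^{s,N+m}\to\mathrm{Ext}^{s,2N+m},\qquad c\cdot x\mapsto c\cdot Sq^0x,$$
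*identify all Adams differentials whose source and target lie in this range.*

So a $Sq^0$-family $x_j$ with all members nonzero behaves in one of two ways. Either there are fixed classes $c_a$, families $y_{a,j}$ and an $r$ such that
$$d_r(x_j)=\sum_a c_a\,y_{a,j}\ne0\quad\text{for all large } j,$$
or, for every $r$, all but finitely many $x_j$ are nonzero on the $E_r$-page.

**Theorem 2.5.** *If, for some $i>0$, we have $Sq^ix_j\ne0$ for all $j$, then the first alternative holds with $r\le i+1$. In particular, it holds for every family of positive filtration whose members have nonzero squares.*

### 2.2. Leitfaden for the proof and conventions

Theorem 2.1 comes from the filtered comparisons
$$W_p\longleftarrow U\longrightarrow\Omega/I^{p-1}\longleftarrow\Omega/I^{q}\longrightarrow(\text{Adams filtration of }S).$$
Here $U$ is the universal cosimplicial solution of (2.1), and $\Omega$ is the cobar construction of $BP_*BP$. Section 3 treats the first two arrows and Section 5.1 the last.

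Theorem 2.4(2) comes from maps of cosimplicial spectra
$$B_1\longleftarrow C_1\xrightarrow{\ \sim\ }C_2\longrightarrow B_2.$$
Here $B_\rho$ is an ultraproduct of Adams resolutions near degree $\rho N$, and $C$ is built from a perfect ring, whose Frobenius gives the middle map. The outer maps are isomorphisms on $E_2$-terms by Section 4.

We use the following conventions.

- We write $H=H\mathbb F_p$, $A$ for the Steenrod algebra, and $\mathrm{Ext}=\mathrm{Ext}_A(\mathbb F_p,\mathbb F_p)$.
- The cochains of a cosimplicial ring are the normalized ones, with the cup product.
- The operations $Sq^i\colon\mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s+i,2t}$ are those of the cosimplicial commutative ring $A_*^{\otimes\bullet}$ [May2].
- Differentials are compared up to the usual sign conventions.
- Ultraproducts of spectra commute with homotopy groups and with finite limits.

## 3. A universal cosimplicial ring

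In this section $p$ is odd.

### 3.1. The context

A *solution* in a cosimplicial commutative $\mathbb Z_{(p)}$-algebra is a collection of cochains $v,z,h,b$ satisfying (2.1) with $v_0=p$.

There is a universal solution. The ring $U^n$ is generated by the entries of symbols $v[\alpha]$, $z[\alpha\beta]$, $h[\alpha\beta]$, $b[\alpha\beta\gamma]$, with increasing indices in $\{0,\dots,n\}$, subject to
$$\begin{aligned}
v[\beta]-v[\alpha]&=p\,z[\alpha\beta]+v[\alpha]h[\alpha\beta],\\
h[\beta\gamma]-h[\alpha\gamma]+h[\alpha\beta]&=p\,b[\alpha\beta\gamma]-h[\alpha\beta]h[\beta\gamma],\\
z[\beta\gamma]-z[\alpha\gamma]+z[\alpha\beta]&=-v[\alpha]b[\alpha\beta\gamma]-z[\alpha\beta]h[\beta\gamma],\\
b[\beta\gamma\delta]-b[\alpha\gamma\delta]+b[\alpha\beta\delta]-b[\alpha\beta\gamma]&=b[\alpha\beta\gamma]h[\gamma\delta]-h[\alpha\beta]b[\beta\gamma\delta].
\end{aligned}\tag{3.1}$$
The cosimplicial operators act on the indices, and a symbol with a repeated index is zero. The ring $U$ is graded by weight.

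**Lemma 3.1.** *The ring $U^n$ is polynomial on the entries of the symbols with first index $0$.*

*Proof.* Put $\alpha=0$ in (3.1). Since $1+h[0\beta]$ is invertible, these equations express every symbol in terms of the stated ones.

To see that they are independent, consider the polynomial ring over $\mathbb Q$ on the entries of all $v[\alpha]$ and $h[\alpha\beta]$. Define $z$ and $b$ in this ring by the first two equations. The last two then hold, so this ring is a quotient of $U^n\otimes\mathbb Q$.

It has $n+1$ generators of the weight of $v_l$, and $\binom{n+1}2=n+\binom n2$ generators of the weight of $h_{il}$. The same numbers occur in the statement. Comparing dimensions in each weight proves independence. ∎

Let $\mathfrak m\subset U^n$ be generated by $p$ and the entries of $v[0]$. By (3.1) this is a cosimplicial ideal. We write $\mathrm{gr}^a$ for the associated graded pieces and $v_0$ for the class of $p$.

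### 3.2. Examples

Let $K$ be the Dold–Kan functor from cochain complexes to cosimplicial abelian groups. The shuffle map makes $K(W_p)$ a cosimplicial commutative ring. Its cochain algebra is $W_p$, because the shuffle and Alexander–Whitney maps compose to the identity. The generators of $W_p$ therefore form a solution and define a filtered map $U\to K(W_p)$.

For the second example, let $\Omega^n=\pi_*BP^{\wedge(n+1)}$ and $I=(p,v_1,v_2,\dots)$, with Araki's generators $v_l$. The ring $\mathrm{gr}_I\,\Omega^n$ is polynomial, so
$$py\in I^p\quad\text{implies}\quad y\in I^{p-1}.\tag{3.2}$$

**Lemma 3.2.** *There is a solution in $\Omega/I^{p-1}$ with the given $v_l$, with $z_l=t_l$ and $h_{il}=t_{l-i}^{p^i}$, and with*
$$b_{il}\equiv\frac1p\Big(\sum_jm_j^p-\big(\sum_jm_j\big)^p\Big)\bmod I,\qquad m_j=\big(t_j\otimes t_{l-i-j}^{p^j}\big)^{p^{i-1}},\quad 0\le j\le l-i.$$

*Proof.* We use the formula [Rav, A2.2.6]
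$$\sum\nolimits^Ft_i\,\eta_R(v_j)^{p^i}=\sum\nolimits^Fv_i\,t_j^{p^i},\qquad v_0=p,\quad t_0=1.$$
Every summand lies in $I$, and the formal group law $F$ is additive modulo terms of degree $p$. Hence
$$\eta_R(v_l)\equiv\sum_{i=0}^lv_it_{l-i}^{p^i}\bmod I^p.$$
This is the first equation of (2.1) modulo $I^p$.

Next, $\Delta t_k\equiv\sum_jt_j\otimes t_{k-j}^{p^j}$ modulo $I$. So $\Delta(t_{l-i}^{p^{i-1}})\equiv\sum_j m_j$ modulo $I$, and taking $p$th powers gives
$$\Delta h_{il}\equiv\big(\sum_jm_j\big)^p\bmod pI+I^p.$$
Also $(dh+hh)_{il}=\sum_jm_j^p-\Delta h_{il}$. Thus there is a $b$ with the stated reduction such that $dh+hh\equiv pb$ modulo $I^p$.

By (3.2), $b$ is normalized modulo $I^{p-1}$. Applying $d$ to the two congruences shows that $p$ times the last two equations of (2.1) hold modulo $I^p$. By (3.2), these equations hold modulo $I^{p-1}$. ∎

The resulting filtered map $U\to\Omega/I^{p-1}$ takes weight $\lambda$ to internal degree $q\lambda(p)$.

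### 3.3. The May filtration

**Proposition 3.3.** *Suppose that $\lambda$ has coefficients less than $p$, and let $N=\lambda(p)$.*

1. *The map $\mathrm{gr}^aU(\lambda)\to\mathrm{gr}^aW_p(\lambda)$ is a quasi-isomorphism for all $a$.*
2. *For $a\le p-2$, the cone of $\mathrm{gr}^aU(\lambda)\to\mathrm{gr}^a\Omega_{qN}$ has no cohomology in degrees $c<p-a$.*

*Proof.* Give the generators the May degrees
$$|v_l|=2l+1,\quad|z_l|=2l-1,\quad|h_{il}|=2(l-i)-1,\quad|b_{il}|=p\,(2(l-i)-1).$$
These define increasing multiplicative filtrations on $\mathrm{gr}\,W_p$ and, by Lemma 3.1, on $\mathrm{gr}\,U^n$.

In $\mathrm{gr}\,U$ the terms $pb$ and $vb$ of (3.1) disappear. Every remaining term on the right has smaller May degree than the left side. By induction on the May degree, the cosimplicial operators are filtered, and the leading terms of the symbols satisfy (3.1) with right side zero. The May associated graded of $\mathrm{gr}\,U$ is therefore
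$$\mathbb F_p[v_0]\otimes\bigotimes_g\mathrm{Sym}\,K(\mathbb F_p\cdot g),$$
where $g$ runs over the generators of $W$.

In weight $\lambda$, only the powers $\mathrm{Sym}^e$ with $e<p$ occur. These are the images of the symmetrizing idempotents on tensor powers. By the Eilenberg–Zilber theorem, their cohomology is the graded symmetric power of $\mathbb F_p\cdot g$. So the cohomology in weight $\lambda$ has as a basis the monomials of $W$ of that weight, formed by cup product.

On the May associated graded of $\mathrm{gr}\,W_p$ the differential is zero, and the comparison map matches these bases. This proves (1).

Now $\mathrm{gr}\,\Omega$ is the cobar construction of $P=\mathbb F_p[t_1,t_2,\dots]$ with coefficients in $\mathbb F_p[v_0,v_1,\dots]$. Filter it multiplicatively, giving $t_k^{p^j}$ degree $2k-1$ and $v_l$ degree $2l+1$, as in [Rav, 3.2.5]. The associated graded of $P$ is a tensor product of algebras $\mathbb F_p[y]/y^p$ on the primitives $y=t_k^{p^j}$, and the coaction becomes trivial.

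The cohomology is thus free graded commutative on the $v_l$, the classes $[y]$, and the classes $\sum_{0<e<p}\frac1p\binom pe[y^e|y^{p-e}]$.

In Lemma 3.2, the two extreme $m_j$ have May degree $2(l-i)-1$ and the others have smaller degree. So the leading term of $b_{il}$ is, up to sign, the last class above with $y=t_{l-i}^{p^{i-1}}$. The map from $\mathrm{gr}\,U$ is therefore filtered and matches the two sets of generators.

On the cohomology of the May associated graded, our map is thus the inclusion of the monomials of weight $\lambda$ into the monomials of all weights $\mu$ with $\mu(p)=N$. A monomial with $a+c<p$ has fewer than $p$ factors, so its weight has coefficients less than $p$. By uniqueness of base $p$ expansions, $\mu=\lambda$. The cokernel is concentrated in degrees $c\ge p-a$, which proves (2). ∎

## 4. Frobenius and the Steenrod algebra

In this section $p=2$.

### 4.1. A Noetherian class of modules

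Let $A^{(k)}$ be the quotient of $A$ dual to the subalgebra of $2^k$th powers in $A_*$. It is a copy of $A$ with degrees multiplied by $2^k$. Put $A^{(\infty)}=\mathbb F_2$.

For a graded $A^{(k)}$-module $M$ and $k\le l\le\infty$, let
$$T_b^{k,l}M=\mathrm{Tor}_b^{A^{(k)}}(A^{(l)},M).$$
There are change of rings spectral sequences of $A$-modules
$$T_a^{l,l'}T_b^{k,l}M\Rightarrow T_{a+b}^{k,l'}M.\tag{4.1}$$

Let $V\subset H^*\mathbb{RP}^\infty$ be the span of the classes $y^{2^i}$, and let $V_{>k}$ be the span of those with $i>k$. Let $\mathcal C$ be the smallest class of graded $A$-modules that contains all shifts of the $V^{\otimes e}$, $e\ge0$, and is closed under subquotients and extensions. It is closed under tensor products.

We use the classical facts that $V^{\otimes e}$ is a finitely generated unstable module and that such modules are Noetherian [Sch, Chapter 1]. Thus every module in $\mathcal C$ is finitely generated.

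**Lemma 4.1.** *If $M\in\mathcal C$ is an $A^{(k)}$-module and $l<\infty$, then $T_b^{k,l}M\in\mathcal C$.*

*Proof.* By (4.1) we may take $l=k+1$. The submodule $V_{>k}$ is an $A^{(k+1)}$-module of finite codimension in $V$. Hence $V$, and then every module in $\mathcal C$, has a finite filtration whose quotients are $A^{(k+1)}$-modules. So we may assume that $M$ is an $A^{(k+1)}$-module.

The Hopf kernel of $A^{(k)}\to A^{(k+1)}$ is the exterior algebra $E$ on the rescaled Milnor primitives. It acts trivially on $M$, so
$$T_b^{k,k+1}M\cong\mathrm{Tor}_b^E(\mathbb F_2,\mathbb F_2)\otimes M.$$
The iterated coproduct embeds $\mathrm{Tor}^E_b$ in $(\mathrm{Tor}^E_1)^{\otimes b}$ as an $A$-module, because the cohomology of $E$ is generated in degree one.

Finally, $\mathrm{Tor}_1^E$ has one basis element in each degree $2^i-2^k$ with $i>k$. For degree reasons, an algebra generator $Sq^{2^e}$ can only connect consecutive basis elements. Milnor's formula $Q_{i+1}=[Sq^{2^{i+1}},Q_i]$ shows that all consecutive ones are connected. So $\mathrm{Tor}_1^E\cong\Sigma^{-2^k}V_{>k}$, which lies in $\mathcal C$. ∎

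**Lemma 4.2.** *Let $M\in\mathcal C$ be an $A^{(k)}$-module concentrated in degrees greater than $m$. For each $s$ there is a $j$ such that $T_s^{k,\infty}M$ vanishes in all degrees congruent to $m$ modulo $2^j$.*

*Proof.* We induct on $s$, for all $k$ and $M$ at once. Let $d_1,\dots,d_n>m$ be the degrees of a set of generators of $M$. Choose $l\geq k$ with $2^l>d_i-m$ for all $i$, and use (4.1) with $l'=\infty$.

The module $T_0^{k,l}M$ lives in degrees congruent to some $d_i$ modulo $2^l$. So do the terms $T_a^{l,\infty}T_0^{k,l}M$. None of these degrees is congruent to $m$.

For $b\ge1$, the module $T_b^{k,l}M$ lies in $\mathcal C$ by Lemma 4.1, and it is concentrated in degrees greater than $m$. The inductive hypothesis applies to the finitely many terms $T_{s-b}^{l,\infty}T_b^{k,l}M$. ∎

### 4.2. The Künneth formula

*Proof of Theorem 2.4(1).* For $m<0$, apply Lemma 4.2 to $M=\mathbb F_2$.

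Let $m\ge0$, choose $k\ge1$ with $2^k>m$, and put $M_b=T_b^{0,k}\mathbb F_2$. Consider the spectral sequence
$$E_2^{a,b}=\mathrm{Ext}^a_{A^{(k)}}(M_b,\mathbb F_2)\Rightarrow\mathrm{Ext}^{a+b}.$$
It is a spectral sequence of modules over $\mathrm{Ext}_{A^{(k)}}(\mathbb F_2,\mathbb F_2)$. In internal degree $m$ it is concentrated in $a=0$, so the degree $m$ part of $M_b$ is dual to $\mathrm{Ext}^{b,m}$.

The module $M_b$ splits according to degree modulo $2^k$. The summand containing degree $m$ has nothing in lower degrees. It therefore surjects onto its degree $m$ part, with kernel a module in $\mathcal C$ concentrated in degrees greater than $m$.

Apply Lemma 4.2 to this kernel. For $a+b\le s_0$ and $N$ divisible by a large power of $2$, multiplication gives
$$\mathrm{Ext}^{b,m}\otimes\mathrm{Ext}_{A^{(k)}}^{a,N}(\mathbb F_2,\mathbb F_2)\cong E_2^{a,b,N+m}.$$
These classes are products of permanent cycles. Hence, for $s\le s_0$,
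$$\bigoplus_b\mathrm{Ext}^{b,m}\otimes\mathrm{Ext}^{s-b,N}_{A^{(k)}}(\mathbb F_2,\mathbb F_2)\cong\mathrm{Ext}^{s,N+m}.\tag{4.2}$$

Inflation from $A^{(k)}$ to $A$ is $(Sq^0)^k$. The case $m=0$, $k=1$ of (4.2) is therefore the claim about $Sq^0$. The case $m=0$ for general $k$ lets us replace $A^{(k)}$ by $A$ in (4.2). ∎

### 4.3. Perfect algebras

We use two facts from [Lur2, §5.2]. First, a perfect $\mathbb F_2$-algebra $R$ has vanishing $\mathbb E_\infty$-cotangent complex over $H$. Second, it has a functorial connective $\mathbb E_\infty$-ring of spherical Witt vectors $\mathbb S_R$, flat over the $2$-complete sphere, with $H\wedge\mathbb S_R\simeq HR$.

**Lemma 4.3.** *Let $\Lambda$ be a connective, truncated $\mathbb E_\infty$-ring with $\pi_0\Lambda=\mathbb F_2$ that admits a map from $H$. For a perfect $\mathbb Z[1/2]$-graded $\mathbb F_2$-algebra $R$, there is a graded $\Lambda$-algebra $\Lambda\langle R\rangle$ with homotopy $\pi_*\Lambda\otimes R$ such that*
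$$\mathrm{Map}_\Lambda(\Lambda\langle R\rangle,B)\simeq\mathrm{Hom}(R,\pi_0B)$$
*for all connective, truncated, graded $\mathbb E_\infty$-algebras $B$ over $\Lambda$. It is functorial in $(\Lambda,R)$, and its underlying ungraded algebra is $\Lambda\wedge\mathbb S_R$.*

*Proof.* Take $\Lambda\otimes_HHR$. Its cotangent complex over $\Lambda$ vanishes, as may be checked after forgetting the grading. The Postnikov tower of $B$ consists of square-zero extensions [Lur1, §7.4.1], which gives the universal property.

That property does not involve the map from $H$, so it implies functoriality. The ungraded algebra $\Lambda\wedge\mathbb S_R$ is flat over $\Lambda$ with $\pi_0=R$. The ungraded version of the universal property therefore supplies the last equivalence. ∎

For a cosimplicial perfect algebra $R^\bullet$, we have
$$H^s(R^\bullet)=\pi_{-s}\mathrm{Tot}(H\wedge\mathbb S_{R^\bullet}).$$
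Let $\theta^i$ be the operation on these groups induced by the topological square $H\to\Sigma^iH$.

**Lemma 4.4.** *On $H^s(R^\bullet)$, for $s\ge1$, we have $Sq^i=Sq^0\theta^i$.*

*Proof.* Suppose first that $R^\bullet$ is the ring of $\mathbb F_{2^f}$-valued functions on a levelwise finite simplicial set. Then $\theta^i$ is the linear extension of the usual square, $Sq^i$ is its Frobenius-semilinear extension, and $Sq^0$ is Frobenius on the coefficients. So the identity holds.

Both sides are natural. It therefore suffices to treat the universal class $\iota$ in the perfection of $\mathrm{Sym}\,K(\mathbb F_2[-s])$. By [Pri], the cohomology of this ring is polynomial on the classes $(Sq^0)^aSq^J\iota$, where $a\in\mathbb Z$ and $J$ is admissible of excess less than $s$.

Evaluate on $\mathbb F_{2^f}$-points. By Serre's computation, the classes with $a$ in any interval of length $f$ become polynomial generators of $H^*(K(\mathbb F_{2^f},s);\mathbb F_{2^f})$. These evaluation maps are thus jointly injective, and the first case applies. ∎

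## 5. The proofs of the main theorems

### 5.1. Reduction to the cobar construction: Descent

Let $p$ be odd and put
$$\Gamma^wX=\mathrm{Tot}\ \tau_{\ge w}(H^{\wedge(\bullet+1)}\wedge X).$$
This is the décalage of the Adams tower. Its spectral sequence is the Adams spectral sequence from the $E_2$-term on [Lev, §6], and
$$\pi_k(\Gamma^w/\Gamma^{w+1})S=\mathrm{Ext}^{w-k,w}.$$

For $w<w'$, the map
$$(\Gamma^w/\Gamma^{w'})S\to\mathrm{Tot}\,(\Gamma^w/\Gamma^{w'})BP^{\wedge(\bullet+1)}\tag{5.1}$$
is an equivalence. To see this, interchange the two totalizations. For fixed $n$, the complex $\pi_*(H^{\wedge(n+1)}\wedge BP^{\wedge(\bullet+1)})$ resolves $\pi_*H^{\wedge(n+1)}$, because the unit of $H_*BP$ splits over $\mathbb F_p$. Only the finitely many homotopy groups in $[w,w')$ are involved.

The Adams spectral sequence of $BP^{\wedge(n+1)}$ collapses, and its Adams filtration is the $I$-adic one [Mil]. Therefore
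$$\pi_k(\Gamma^w/\Gamma^{w'})BP^{\wedge(n+1)}=(I^{w-k}\Omega^n/I^{w'-k}\Omega^n)_k,$$
where nonpositive powers of $I$ are the unit ideal. This group vanishes unless $q$ divides $k$ and $k<w'$.

Now fix $w=qN$. For $0\le a\le a'\le q$, the $w$-connective cover of $(\Gamma^{w+a}/\Gamma^{w+a'})BP^{\wedge(n+1)}$ has a single homotopy group. The remaining homotopy lies in degrees at most $w-q$.

Taking these covers and using (5.1), we obtain a map of spectra filtered by $a$,
$$\mathrm{Tot}\ \Sigma^wH\big((I^a\Omega/I^q\Omega)_w\big)\longrightarrow(\Gamma^{w+a}/\Gamma^{w+q})S.\tag{5.2}$$
On subquotients it induces isomorphisms
$$H^c(I^a\Omega/I^{a'}\Omega)_w\cong\pi_{w-c}(\Gamma^{w+a}/\Gamma^{w+a'})S\qquad(c<q).\tag{5.3}$$

In particular, for $s<p$ and $0\le a<q$,
$$\mathrm{Ext}^{s,w+a}\cong H^{s-a}(\mathrm{gr}^a\Omega)_w,\tag{5.4}$$
which vanishes if $a>s$. This isomorphism comes from resolving $\mathbb F_p$ by the cosimplicial comodule algebra $H_*BP^{\wedge(\bullet+1)}$, so it is multiplicative.

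### 5.2. Finishing the proof: Odd primes

*Proof of Theorem 2.1.* For $a\le p-2$, Proposition 3.3 and (5.4) give the isomorphisms. They are multiplicative because the maps out of $U$ are ring maps. If $a>s$, both sides vanish.

It remains to consider $a=s=p-1$, where $c=0$. On either side, the coefficient of $z_l=t_l$ in the differential of a polynomial $f(v_0,v_1,\dots)$ is $v_0\,\partial f/\partial v_l$. So the cocycles of polynomial degree $a<p$ are the multiples of $v_0^a$, on both sides. The position $a=s=p-1$ is neither the source nor the target of a differential in our range.

Next we compare differentials. Consider one with target in filtration $s<p$ and internal degree in $[w,w+q)$. Suppose that its source, of filtration $s'$, has internal degree $w-q+a'<w$. Then
$$a'\ge q-(s-s')+1>s',$$
so the source vanishes by (5.4). All differentials in our range therefore lie within one of the windows $[w,w+q)$.

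The map (5.2) and the two maps out of $U$ are filtered, and they are isomorphisms on the initial pages in the positions concerned. If a differential has target in filtration less than $p$, then so does every shorter differential from its source, and every differential into its source or target. Induction on the length identifies the cycles, the boundaries and the differentials. ∎

*Proof of Corollary 2.2.* Let $\mathcal F$ be a nonprincipal ultrafilter on the primes, let $k=\prod_{\mathcal F}\mathbb F_p$, and put $M=a+r$. The ring $\prod_{\mathcal F}\mathbb Z/p^M$ is Artinian local of length $M$, contains $\mathbb Q$, and has maximal ideal generated by $(p)_p$. By Cohen's theorem it is $k[v_0]/v_0^M$. Hence
$$\prod\nolimits_{\mathcal F}W_p(\lambda)/\mathfrak m^M\cong k\otimes W(\lambda)/\mathfrak m^M$$
as filtered complexes.

These quotients determine $E_r^{a,*}$, and ultraproducts are exact. By Theorem 2.1, the set of primes at which the two dimensions agree belongs to $\mathcal F$. Since $\mathcal F$ was arbitrary, that set is cofinite. ∎

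*Proof of Corollary 2.3.* Write $k=w-c$ with $w=q\lambda(p)>0$ and $0\le c<q$, where the coefficients of $\lambda$ are less than $p$. By Theorem 2.1, this stem contains nothing in filtration less than $\min(c,p)$. If $c=0$, it contains nothing in filtration less than $p$, by the computation of cocycles above. So we may assume $1\le c<p$.

Choose a nonzero coefficient $\lambda_n$ of $\lambda$. Let $D$ be the derivation of $W$ that multiplies weight $\mu$ by $\mu_n$. Define a $\mathbb Z[v_0]$-linear derivation $\kappa$ of degree $-1$ by
$$\kappa v=\kappa h=0,\qquad\kappa z=Dv,\qquad\kappa b=Dh.$$
Then $d\kappa+\kappa d=v_0D$. Indeed, both sides are derivations commuting with $d$, and they agree on $v$ and $h$.

The derivation $\kappa$ preserves the powers of $\mathfrak m$, and $\lambda_n$ is a unit at $p$. Therefore $p$ annihilates $H^c(W_p(\lambda)/\mathfrak m^{p-c})$. By Proposition 3.3 and (5.3), it annihilates $\pi_k(\Gamma^w/\Gamma^{w+p-c})S$.

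Any $y\in\pi_kS$ lifts to $\Gamma^wS$, since the groups of filtration less than $c$ vanish. Then $py$ lifts to $\Gamma^{w+p-c}S$, so it has Adams filtration at least $p$. ∎

### 5.3. Finishing the proof: Frobenius

Let $p=2$.

*Proof of Theorem 2.4(2).* If the claim fails, there are counterexamples $N_1,N_2,\dots$ whose $2$-adic valuations tend to infinity. Fix a nonprincipal ultrafilter $\mathcal F$ on the indices. For $\rho\in\mathbb Z[1/2]$, the number $\rho N_j$ is an integer for almost all $j$. Define
$$\Lambda^n=\tau_{\le m_0}H^{\wedge(n+1)},\qquad B^n_\rho=\prod\nolimits_{\mathcal F}\Sigma^{-\rho N_j}\,\tau_{[\rho N_j,\ \rho N_j+m_0]}H^{\wedge(n+1)}.$$

By part (1), for $s\le s_0$ and large $j$, no differential enters these windows of internal degree from below. In the range of the theorem, the Bousfield–Kan spectral sequence of $B_\rho^\bullet$ is therefore the ultraproduct of the corresponding parts of the Adams spectral sequence.

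*Step 1: $B^\bullet$ is a cosimplicial graded $\mathbb E_\infty$-algebra over $\Lambda^\bullet$.*

On graded spectra, consider the t-structure whose connective objects are $w$-connective in grading $w$. It is compatible with Day convolution. So the functor $Y\mapsto(\tau_{[w,w+m_0]}Y)_{w\in\mathbb Z}$ is lax symmetric monoidal.

It remains to make $\rho\mapsto(S^{-\rho N_j})_j$ a symmetric monoidal functor from $\mathbb Z[1/2]$ to the ultrapower of the category of $2$-local spectra.

The Picard spectrum of the category of spectra has $\pi_0=\mathbb Z$ and finite higher homotopy groups. Let $Q$ be its quotient by the odd-primary part of its $1$-connective cover. This part is $2$-connective, and the homotopy of the $2$-local Picard spectrum is $2$-local in degrees at least $2$. So the map to the latter factors through $Q$.

The higher homotopy groups of $\prod_{\mathcal F}Q$ are finite $2$-groups, and $H\mathbb Z[1/2]$ has no cohomology with such coefficients. The homomorphism $\rho\mapsto(-\rho N_j)_j$ therefore lifts to a map $H\mathbb Z[1/2]\to\prod_{\mathcal F}Q$. This is the required functor.

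The algebra structure over $\Lambda^\bullet$ comes from the diagonal map $\Lambda^\bullet\to B_0^\bullet$.

*Step 2: a perfect model for $\pi_0B^\bullet$.*

We have $\pi_0B^n_\rho=\prod_{\mathcal F}(A_*^{\otimes n})_{\rho N_j}$. Let
$$R^n_\rho=\lim\big(\cdots\to\pi_0B^n_{\rho/4}\to\pi_0B^n_{\rho/2}\to\pi_0B^n_\rho\big),$$
where the maps are Frobenius. This is a cosimplicial perfect graded ring.

The $\lim^1$ of the tower vanishes. Indeed, any finitely many of the equations $y_e-y_{e+1}^2=u_e$ can be solved, and the ultraproduct is countably saturated.

By part (1), the transition maps are quasi-isomorphisms. Hence
$$H^s(R_\rho^\bullet)\cong\prod\nolimits_{\mathcal F}\mathrm{Ext}^{s,\rho N_j}.\tag{5.5}$$

*Step 3: comparison.*

Put $C^\bullet=\Lambda^\bullet\langle R^\bullet\rangle$. Lemma 4.3 lifts the projection $R^\bullet\to\pi_0B^\bullet$ to a map $C^\bullet\to B^\bullet$. By the Eilenberg–Zilber theorem, the induced map on Bousfield–Kan $E_2$-terms is the product
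$$\bigoplus_b\mathrm{Ext}^{b,m}\otimes H^{s-b}(R^\bullet_\rho)\longrightarrow\prod\nolimits_{\mathcal F}\mathrm{Ext}^{s,\rho N_j+m},\qquad 0\le m\le m_0.$$
It is an isomorphism by (5.5) and part (1). So $C_\rho^\bullet$ and $B_\rho^\bullet$ have isomorphic spectral sequences.

Frobenius is an isomorphism from $(R_\rho)_\rho$ to $(R_{2\rho})_\rho$. By Lemma 4.3, it induces an equivalence $C_1^\bullet\simeq C_2^\bullet$ of $\Lambda^\bullet$-modules.

We obtain an isomorphism between the spectral sequences of $B_1^\bullet$ and $B_2^\bullet$. On $E_2$-terms it is the ultraproduct of the maps $\Phi$. Only finitely many groups and differentials are under consideration, so Łoś's theorem shows that $\Phi$ identifies the differentials for $\mathcal F$-almost all $j$. This contradicts the choice of the $N_j$. ∎

### 5.4. Comparison to Steenrod operations

*Proof of Theorem 2.5.* Let $x_j\in\mathrm{Ext}^{s,2^jt}$. The hypothesis forces $s\ge1$.

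Suppose that $d_2,\dots,d_{i+1}$ vanish on $x_j$ for infinitely many $j$. Apply the constructions of Section 5.3 with $N_j=2^jt$, $m_0=i$, and an ultrafilter containing this set of indices.

By (5.5), the $x_j$ define a class $x\in H^s(R_1^\bullet)$. It is a permanent cycle for $C_1^\bullet$, since $C^\bullet$ is $i$-truncated. It therefore lifts to $\pi_{-s}$ of
$$\mathrm{Tot}\,C^\bullet\simeq\mathrm{Tot}_m\,\mathrm{Tot}_n(\Lambda^m\wedge\mathbb S_{R^n}).$$
In particular, the two cofaces
$$H=\Lambda^0\rightrightarrows\Lambda^1=\tau_{\le i}(H\wedge H)$$
take the same value on $x$.

Consider the map $H\wedge H\to\Sigma^iH$ that applies the topological $i$th square to the second factor and then multiplies. It factors through $\Lambda^1$. Its composite with one coface is the $i$th square. Its composite with the other is zero, since $i>0$. Hence $\theta^ix=0$.

By Lemma 4.4, $Sq^ix=0$. By (5.5), $Sq^ix_j=0$ for infinitely many $j$, contrary to the hypothesis.

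So all but finitely many $x_j$ support a nonzero differential of length at most $i+1$. By Theorem 2.4(2), its length and its formula are eventually independent of $j$. ∎
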